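\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prob}[equation]{Problem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\del}{\partial}

\begin{document}

\title[Bounded eigenfunctions on the three-sphere]{A uniformly bounded orthonormal basis of eigenfunctions on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a real orthonormal basis of Laplace eigenfunctions on the round three-sphere whose supremum norms are bounded independently of the eigenvalue.
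Hence the existence of such a basis does not characterize flat manifolds, which answers a question of Toth and Zelditch.
The construction takes place on the Bohr--Sommerfeld lattice of $\CP^1$.
It gives a basis of every irreducible representation of $\SU(2)$ in which the group acts with uniformly bounded $\ell^1$-norm.
We also treat the quotients of $S^3$ by finite subgroups of $\SU(2)$, and obtain uniformly bounded orthonormal bases of holomorphic sections for the powers of any ample line bundle.
\end{abstract}

\tableofcontents

\section{Introduction}
We construct an orthonormal basis of $L^2(S^3)$ which consists of eigenfunctions of the Laplacian and is bounded in $L^\infty(S^3)$.
The basis is explicit, and it comes from the geometric quantization of $\CP^1$ in its real polarization.

\subsection{Bounded eigenfunctions and bounded holomorphic sections}
We begin with the problem and its history.

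\begin{defn}
A {\it bounded eigenbasis} of a closed Riemannian manifold $M$ is an orthonormal basis $\{\phi_j\}_j$ of $L^2(M)$, consisting of Laplace eigenfunctions, such that $\sup_j \|\phi_j\|_{L^\infty} < \infty$.
\end{defn}

The characters of a flat torus form a bounded eigenbasis.
Toth and Zelditch \cite{TZ} asked whether this is a feature of flat manifolds only.
They obtained an affirmative answer for the joint eigenfunctions of quantum completely integrable Laplacians.
On a round sphere the eigenspaces are large, and there are many other bases to choose from.

\begin{prob}\label{prob_intro}
Must a closed Riemannian manifold with a bounded eigenbasis be flat?
In particular, does a round sphere of dimension at least two have a bounded eigenbasis?
\end{prob}

The strongest earlier results that we know of are of two kinds.
The first concerns complete bases.
Random bases of spherical harmonics lose only a power of the logarithm of the eigenvalue $\lambda$, by VanderKam \cite{VanderKam}, and Burq and Lebeau \cite{BL} showed that the loss is of order $\sqrt{\log \lambda}$.
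The second concerns bounded systems which are not complete.
Bourgain constructed uniformly bounded orthonormal bases of the homogeneous holomorphic polynomials on $S^3$ \cite{Bourgain85} and on $S^5$ \cite{Bourgain16}.
On $S^3$ this gives $k+1$ bounded functions in the $k$-th eigenspace, whose dimension is $(k+1)^2$.
On $S^2$, Han \cite{Han} constructs bounded spherical harmonics under a hypothesis on point configurations.

Our main result, Theorem \ref{thm_sphere}, is that the round $S^3$ has a bounded eigenbasis of real functions.
So the first question in Problem \ref{prob_intro} has a negative answer in every dimension $\ge 3$, and the second has a positive answer for $S^3$.
We do not settle the case of $S^2$ or of higher dimensional spheres.
Nor do we address manifolds on which {\it all} normalized eigenfunctions are uniformly bounded.

Bourgain's theorems raise a companion question, posed by Shiffman \cite{Shiffman}.
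Do the spaces $H^0(X; L^k)$, for a positive line bundle $L$ on a compact K\"ahler manifold $X$, have uniformly bounded orthonormal bases?
Shiffman found bounded orthonormal systems which span a fixed fraction of the dimension.
Marzo and Ortega-Cerd\`a \cite{MOC} reached the fraction $1-\epsilon$, with a bound depending on $\epsilon$.
The tool which we develop for quotients of $S^3$ gives complete bases for every $(X, L)$, and in particular for homogeneous polynomials in any number of variables (Theorem \ref{thm_kahler}).

\subsection{A motivation for the construction --- The Bohr--Sommerfeld lattice}
The eigenfunctions of $S^3 = \SU(2)$ are the matrix coefficients of the irreducible representations $\rho_k$.
Suppose that, in some orthonormal basis, every column of every matrix $\rho_k(g)$ has bounded $\ell^1$-norm.
Then the discrete Fourier transform of each column produces a bounded eigenbasis.
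So we look for a basis in which all the matrices $\rho_k(g)$ are sparse.

We take our point of view from Yamashita \cite{Yamashita}.
She regards the quantum Hilbert space of a Lagrangian torus bundle as a space of functions on the lattice of Bohr--Sommerfeld points, and passes between the lattice and the total space by Fourier expansion along the fibers.
Smoothness in the angle variable then becomes concentration on the lattice, and norm estimates become absolutely convergent sums.
She also compares the lattice with K\"ahler quantization, by attaching to each lattice point a holomorphic section with a Gaussian profile.

We apply this dictionary to the fibration $\CP^1 \to [0,1]$, and read it in the opposite direction: smoothness on the lattice becomes concentration in the angle variable.
The fibration degenerates at the poles, so the theorems of \cite{Yamashita} do not apply, and we prove the estimates that we need.
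We cut the lattice into cells whose lengths match the local width of the Gaussian profile.
A smoothly cut off cosine on one cell corresponds to a holomorphic section concentrated near two points of $\CP^1$.
Rotations preserve this kind of concentration, which is the reason for the sparsity.

The cosines can be made exactly orthonormal by the folding procedure of Malvar \cite{Malvar} and of Coifman and Meyer \cite{CM}.
The use of two points in place of one is the idea behind the Wilson bases of Daubechies, Jaffard and Journ\'e \cite{DJJ}.
Our Proposition \ref{prop_two_bounds} is a spherical counterpart, uniform in $k$, of the description of modulation spaces by Wilson bases \cite{FGW}.

\subsection{Outline of the paper}
Section \ref{sec_prelim} describes the representations of $\SU(2)$ on the lattice.
In subsection \ref{subsec_lattice} we define the basis and prove the $\ell^1$-bound, Theorem \ref{thm_sparse}.
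We deduce the result for $S^3$ in subsection \ref{subsec_model}.
In subsection \ref{subsec_general} we pass to quotients of $S^3$.
This step uses a general statement about finite dimensional Hilbert spaces, Proposition \ref{prop_flat}.
Section \ref{sec_kahler} applies the same proposition to holomorphic sections.
Its proof, which is independent of the lattice construction, is in the Appendix.

\subsection{Notations}
\begin{itemize}
\item The letters $C$ and $c$ denote positive constants which may change from line to line. They are absolute unless a dependence is indicated.
\item Inner products are linear in the first variable.
\item For $\xi \in \R$, we write $|\xi|_T$ for the distance from $\xi$ to $2\pi\Z$.
\item For a sequence $h$, we put $D^2h(b) := h(b+1) - 2h(b) + h(b-1)$.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}
Let $\mu$ be the invariant probability measure on $S^3 \subset \C^2$, and identify $S^3$ with $\SU(2)$.
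Fix $k \ge 0$ and put $N := k+1$.
Let $V_k$ be the space of homogeneous polynomials of degree $k$ on $\C^2$, with
\[
\langle f, f' \rangle := N \int_{S^3} f \overline{f'} \, d\mu, \qquad \rho_k(g) f := f \circ g^{-1} \quad (g \in \SU(2)).
\]
For $v, w \in V_k$ we put $\Phi_{v,w}(g) := \sqrt{N} \langle \rho_k(g) w, v \rangle$.
We use the Peter--Weyl theorem and the Schur orthogonality relations in the following form.

\begin{fact}\label{fact_PW}
The eigenvalues of the Laplacian on $S^3$ are the numbers $k(k+2)$, $k \ge 0$.
The corresponding eigenspace $E_k$ is spanned by the functions $\Phi_{v,w}$ with $v, w \in V_k$, and
\[
\int \Phi_{v,w} \overline{\Phi_{v',w'}} \, d\mu = \langle w, w' \rangle \langle v', v \rangle.
\]
\end{fact}

The map $\iota(z_1, z_2) := (-\bar z_2, \bar z_1)$ preserves $\mu$ and commutes with $\SU(2)$.
Hence $Jf := \overline{f \circ \iota}$ is an antiunitary operator on $V_k$ which commutes with $\rho_k$, and
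\begin{equation}\label{eq_J}
J^2 = (-1)^k, \qquad \overline{\Phi_{v,w}} = \Phi_{Jv, Jw}.
\end{equation}

Now we describe the lattice.
The functions $p = |z_1|^2$ and $\theta = \arg z_1 - \arg z_2$ are action-angle coordinates on $\CP^1$, and $\mu$ induces the measure $dp \, d\theta / 2\pi$.
The Bohr--Sommerfeld points of level $k$ are $p = b/k$ with $b \in \{0, \dots, k\}$.
They label the orthonormal basis
\[
\psi_b := \binom{k}{b}^{1/2} z_1^b z_2^{k-b}
\]
of $V_k$.
We identify $f = \sum_b f[b] \psi_b$ with the function $b \mapsto f[b]$ on the lattice.
The polynomial is recovered as a Fourier series along the fibers:
\begin{equation}\label{eq_fourier}
|f(z)| = \Bigl| \sum_{b=0}^k f[b] A_p(b) e^{ib\theta} \Bigr|, \qquad
A_p(b) := \left( \binom{k}{b} p^b (1-p)^{k-b} \right)^{1/2}.
\end{equation}
The operator $J$ is given by
\begin{equation}\label{eq_J_lattice}
(Jf)[k-b] = (-1)^b \overline{f[b]}.
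\end{equation}

The next lemma says that $A_p$ is dominated by a Gaussian of width one in the variable $\sqrt{b}$.

\begin{lem}\label{lem_gauss}
Put $\sigma(b) := 1 + \sqrt{\min(b, k-b)}$. For $k \ge 1$, $0 \le b \le k$ and $0 \le p \le 1$, we have
\[
A_p(b) \le C \sigma(b)^{-1/2} \exp\Bigl( -\tfrac12 \bigl(\sqrt{b} - \sqrt{kp}\bigr)^2 \Bigr).
\]
\end{lem}
\begin{proof}
Put $\beta := b/k$.
Stirling's formula gives $A_\beta(b)^2 \le C/\sigma(b)$.
By the weighted inequality of arithmetic and geometric means,
\begin{align*}
\left( \frac{A_p(b)}{A_\beta(b)} \right)^{1/k}
&= \left( \frac{p}{\beta} \right)^{\beta/2} \left( \frac{1-p}{1-\beta} \right)^{(1-\beta)/2}
\le \sqrt{\beta p} + \sqrt{(1-\beta)(1-p)} \\
&= 1 - \tfrac12 \bigl(\sqrt\beta - \sqrt p\bigr)^2 - \tfrac12 \bigl(\sqrt{1-\beta} - \sqrt{1-p}\bigr)^2.
\end{align*}
Here a factor with exponent zero is read as $1$.
We drop the last square and use $1 - x \le e^{-x}$.
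\end{proof}

To control differences of $A_p$, we use that the second difference of its logarithm does not depend on $p \in (0,1)$:
\begin{equation}\label{eq_log}
D^2 \log A_p(b) = -\frac12 \log \left( \Bigl(1 + \frac1b\Bigr) \Bigl(1 + \frac{1}{k-b}\Bigr) \right) \qquad (0 < b < k).
\end{equation}

\begin{lem}\label{lem_diff}
Let $\ell \ge 2$ be an integer, and let $A$ be a positive function on the integers of $[b - \ell, b + \ell]$, bounded by $M$.
If $|D^2 \log A| \le K \ell^{-2}$ at the interior points, then
\[
|A(b \pm 1) - A(b)| \le C_K M \ell^{-1}, \qquad |D^2 A(b)| \le C_K M \ell^{-2}.
\]
\end{lem}
\begin{proof}
Put $\lambda := \log A(b+1) - \log A(b)$.
Summing the second differences, we get
\[
|\log A(b+m) - \log A(b) - \lambda m| \le K m^2 \ell^{-2} \qquad (|m| \le \ell).
\]
The choices $m = \pm \ell$ give $A(b) e^{|\lambda| \ell} \le e^K M$.
Since $\ell \ge 2$, it follows that
\[
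A(b) |\lambda|^s e^{|\lambda|} \le C_K M \ell^{-s} \qquad (s = 0, 1, 2).
\]
We have $A(b+1) = A(b) e^{\lambda}$ and $A(b-1) = A(b) e^{-\lambda} (1 + O_K(\ell^{-2}))$.
So the claims follow from $|e^{\pm\lambda} - 1| \le |\lambda| e^{|\lambda|}$ and $e^\lambda + e^{-\lambda} - 2 \le \lambda^2 e^{|\lambda|}$.
\end{proof}

\section{The construction}
\subsection{A basis on the lattice}\label{subsec_lattice}
Assume first that $N \ge 4$.
We place the lattice point $b$ at $t = b + \frac12 \in (0, N)$.
Let $n \ge 1$ be the largest integer with $2n(n+1) \le N$.
We cut $[0, N]$ at the points $j^2$ and $N - j^2$ for $1 \le j \le n$, and give both of these points the {\it radius} $j$.
The resulting {\it cells} are
\[
I_j := [j^2, (j+1)^2] \quad (0 \le j < n), \qquad I_n := [n^2, N - n^2],
\]
and their mirror images under $t \mapsto N - t$.
We write $I^*$ for the mirror image of $I$, so that $I_n^* = I_n$.
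The length $\ell$ of $I_j$ is $2j+1$ if $j < n$, and lies in $[2n, 6n+3]$ if $j = n$.
In all cases
\begin{equation}\label{eq_length}
j + 1 \le \ell \le 6j + 3.
\end{equation}
The intervals $(a - \eta, a + \eta)$, where $a$ is a cut point and $\eta$ is its radius, are disjoint and contained in $(0, N)$.

Fix a smooth function $r \colon \R \to [0,1]$ such that $r(x) = 0$ for $x \le -1$ and $r(x)^2 + r(-x)^2 = 1$.
Let $I = [a, a']$ be a cell of length $\ell$, whose endpoints have radii $\eta$ and $\eta'$.
We put
\[
\chi_I(t) := r\Bigl( \frac{t - a}{\eta} \Bigr) \, r\Bigl( \frac{a' - t}{\eta'} \Bigr),
\]
omitting the first factor if $a = 0$ and the second if $a' = N$.
For $0 \le \nu < \ell$ we put
\[
\omega_\nu := \frac{\pi (\nu + \frac12)}{\ell}, \qquad c_{I, \nu}(t) := \sqrt{2/\ell} \, \cos\bigl( \omega_\nu (t - a) \bigr).
\]

\begin{defn}\label{def_basis}
For an index $\alpha = (I, \nu)$, we define $w_\alpha \in V_k$ by
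\[
w_\alpha[b] := \chi_I(b + \tfrac12) \, c_{I, \nu}(b + \tfrac12),
\]
and we put $\alpha^* := (I^*, \ell - 1 - \nu)$.
When $N \le 3$, we use the indices $b \in \{0, \dots, k\}$ and put $w_b := \psi_b$ and $b^* := k - b$.
\end{defn}

\begin{lem}\label{lem_onb}
The vectors $w_\alpha$ form an orthonormal basis of $V_k$, and $J w_\alpha = \pm w_{\alpha^*}$.
\end{lem}
\begin{proof}
For $N \le 3$ this is clear from \eqref{eq_J_lattice}, so let $N \ge 4$.
We regard vectors as functions of the half-integer $t$.
For each $\ell$, the cosine matrix
\begin{equation}\label{eq_dct}
\Bigl( \sqrt{2/\ell} \, \cos \bigl( \pi (\nu + \tfrac12)(m + \tfrac12)/\ell \bigr) \Bigr)_{0 \le \nu, m < \ell}
\end{equation}
is orthogonal.
So the functions $1_I c_{I, \nu}$ form an orthonormal basis.

Define an operator $U$ as follows.
For every cut point $a$ of radius $\eta$ and every half-integer $x \in (0, \eta)$, put
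\begin{align*}
(Uf)(a + x) &:= r(x/\eta) f(a + x) - r(-x/\eta) f(a - x), \\
(Uf)(a - x) &:= r(-x/\eta) f(a + x) + r(x/\eta) f(a - x).
\end{align*}
At all other points put $Uf := f$.
The pairs $\{a + x, a - x\}$ are disjoint and $U$ acts on each of them by a rotation, so $U$ is unitary.
The function $c_{I, \nu}$ is even about the left endpoint of $I$ and odd about the right endpoint.
Substituting this into the formulas gives $U(1_I c_{I, \nu}) = \chi_I c_{I, \nu}$, which proves the first claim.

For the second, let $I = [a, a']$, $t = b + \frac12$ and $x := a' - t$.
We have $\chi_{I^*}(N - t) = \chi_I(t)$.
Since $x$ is a half-integer,
\begin{align*}
c_{I, \nu}(t) &= (-1)^\nu \sqrt{2/\ell} \, \sin(\omega_\nu x), \\
c_{I^*, \ell - 1 - \nu}(N - t) &= \sqrt{2/\ell} \, \cos((\pi - \omega_\nu) x) = \sin(\pi x) \sqrt{2/\ell} \, \sin(\omega_\nu x).
\end{align*}
Here $\sin(\pi x) = \pm (-1)^b$, with a sign which does not depend on $b$.
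The claim now follows from \eqref{eq_J_lattice}.
\end{proof}

The next lemma is the main estimate.
It shows that $w_\alpha$ is concentrated near two points of $\CP^1$.

\begin{lem}\label{lem_pointwise}
Let $N \ge 4$ and $\alpha = (I_j, \nu)$ with $0 \le j \le n$, and let $\ell$ be the length of $I_j$.
For $z \in S^3$ with coordinates $(p, \theta)$, we have
\[
|w_\alpha(z)| \le C \, G_j(p) \sum_{\pm} \frac{1}{1 + \ell^2 |\theta \pm \omega_\nu|_T^2},
\qquad G_j(p) := \exp\Bigl( -\tfrac14 \bigl(j - \sqrt{kp}\bigr)^2 \Bigr).
\]
\end{lem}
\begin{proof}
By continuity we may assume $0 < p < 1$.
Let $S$ be the set of $b \in \{0, \dots, k\}$ with $|b - j^2| \le 4\ell$.
By \eqref{eq_length} and $k \ge 2j^2 - 1$, every $b \in S$ satisfies
\[
|\sqrt{b} - j| \le C, \qquad \sqrt{k - b} \ge j - C.
\]
In particular $\sigma(b) \ge c\ell$ on $S$.
Lemma \ref{lem_gauss} gives
\begin{equation}\label{eq_M}
M := \max_{b \in S} A_p(b) \le C \ell^{-1/2} G_j(p).
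\end{equation}

Put $h(b) := \chi_{I_j}(b + \frac12) A_p(b)$, extended by zero to $\Z$, and $\hat h(\xi) := \sum_b h(b) e^{ib\xi}$.
The support of $h$ lies in $[j^2 - \ell, j^2 + 2\ell]$.
Writing the cosine as a sum of two exponentials in \eqref{eq_fourier}, we get
\[
|w_\alpha(z)| \le \ell^{-1/2} \sum_{\pm} |\hat h(\theta \pm \omega_\nu)|.
\]
In view of \eqref{eq_M}, it is enough to prove
\begin{equation}\label{eq_hhat}
|\hat h(\xi)| \le \frac{C \ell M}{1 + \ell^2 |\xi|_T^2}.
\end{equation}
We always have $|\hat h(\xi)| \le C \ell M$.
This proves \eqref{eq_hhat} when $\ell$ is at most a fixed constant $\ell_0$.

Suppose that $\ell > \ell_0$.
Then $j \ge \ell/9$.
If $\ell_0$ is large enough, every integer $b$ with $|b - j^2| \le 4\ell$ satisfies $\min(b, k - b) \ge c\ell^2$.
By \eqref{eq_log}, we have $|D^2 \log A_p| \le C\ell^{-2}$ on $S$.
So Lemma \ref{lem_diff} applies at every integer in $[j^2 - \ell - 1, j^2 + 2\ell + 1]$.
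At these points, the first and second differences of $A_p$ are bounded by $CM\ell^{-1}$ and $CM\ell^{-2}$.
Both endpoints of $I_j$ have radius at least $\ell/9$, so the first and second differences of $\chi_{I_j}$ are bounded by $C\ell^{-1}$ and $C\ell^{-2}$.
The product rule gives $|D^2 h| \le CM\ell^{-2}$, and hence
\[
|1 - e^{i\xi}|^2 \, |\hat h(\xi)| = \Bigl| \sum_b D^2h(b) e^{ib\xi} \Bigr| \le C M \ell^{-1}.
\]
Together with $|\hat h(\xi)| \le C\ell M$, this proves \eqref{eq_hhat}.
\end{proof}

\begin{prop}\label{prop_two_bounds}
For all $k \ge 0$, we have
\[
\sup_{z \in S^3} \sum_\alpha |w_\alpha(z)| \le C, \qquad \max_\alpha \, N \int_{S^3} |w_\alpha| \, d\mu \le C.
\]
\end{prop}
\begin{proof}
We may assume $N \ge 4$.
By Lemma \ref{lem_onb}, we have $|w_{\alpha^*}| = |w_\alpha| \circ \iota$.
So it is enough to treat the cells $I_0, \dots, I_n$.

The frequencies $\omega_\nu \in (0, \pi)$ of a cell of length $\ell$ are spaced by $\pi/\ell$.
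Hence the angular factor in Lemma \ref{lem_pointwise} has a bounded sum over $\nu$.
Also $\sum_j G_j(p) \le C$.
This proves the first bound.

The integral of the angular factor over $\theta$ is at most $C/\ell$.
The substitution $y = \sqrt{kp}$ gives
\[
N \int_0^1 G_j(p) \, dp \le \frac{N}{k} \int_0^\infty e^{-(j-y)^2/4} \, 2y \, dy \le C(j+1) \le C\ell.
\]
This proves the second bound.
\end{proof}

\begin{thm}\label{thm_sparse}
There is an absolute constant $C$ such that, for all $k \ge 0$, all $g \in \SU(2)$ and all indices $\beta$,
\[
\sum_\alpha |\langle \rho_k(g) w_\beta, w_\alpha \rangle| \le C.
\]
\end{thm}
\begin{proof}
The sum is at most
\[
N \int_{S^3} |w_\beta(g^{-1} z)| \sum_\alpha |w_\alpha(z)| \, d\mu(z).
\]
Since $\mu$ is invariant, Proposition \ref{prop_two_bounds} bounds this by a constant.
\end{proof}

\subsection{The model case --- on $S^3$}\label{subsec_model}
For a subspace $Y \subset V_k$, let $E_k(Y) \subset E_k$ be the span of the functions $\Phi_{v,w}$ with $v \in Y$ and $w \in V_k$.

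\begin{lem}\label{lem_eigen}
Let $Y \subset V_k$ be a $J$-invariant subspace with an orthonormal basis $\{v_m\}_m$ such that
\[
|\langle v_m, w_\alpha \rangle| \le K/\sqrt{N} \qquad \text{for all } m, \alpha.
\]
If $k$ is even, assume also that $Jv_m = v_m$ for all $m$.
Then $E_k(Y)$ has an orthonormal basis of real functions bounded by $CK$.
\end{lem}
\begin{proof}
By Fact \ref{fact_PW}, the functions $\phi_{m, \beta} := \Phi_{v_m, w_\beta}$ form an orthonormal basis of $E_k(Y)$.
Theorem \ref{thm_sparse} gives
\[
|\phi_{m, \beta}(g)| \le \sqrt{N} \sum_\alpha |\langle \rho_k(g) w_\beta, w_\alpha \rangle| \, |\langle w_\alpha, v_m \rangle| \le CK.
\]

It remains to make the basis real.
Let $F_\beta$ be the span of $\{\phi_{m, \beta}\}_m$.
These spaces are mutually orthogonal.
By \eqref{eq_J} and Lemma \ref{lem_onb}, complex conjugation maps $F_\beta$ onto $F_{\beta^*}$.
If $\beta \ne \beta^*$, the functions $\sqrt2 \operatorname{Re} \phi_{m, \beta}$ and $\sqrt2 \operatorname{Im} \phi_{m, \beta}$ therefore form an orthonormal basis of $F_\beta \oplus F_{\beta^*}$.
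If $\beta = \beta^*$, then $Jw_\beta = \pm w_\beta$, so $J^2 w_\beta = w_\beta$ and $k$ is even.
Then $\overline{\phi_{m, \beta}} = \pm \phi_{m, \beta}$, and either $\phi_{m, \beta}$ or $i\phi_{m, \beta}$ is real.
\end{proof}

We can now answer Problem \ref{prob_intro}.

\begin{thm}\label{thm_sphere}
The round sphere $S^3$ has a bounded eigenbasis consisting of real functions.
\end{thm}
\begin{proof}
We apply Lemma \ref{lem_eigen} with $Y = V_k$.
First we define an orthonormal basis $\{w'_\alpha\}_\alpha$.
If $k$ is odd, put $w'_\alpha := w_\alpha$.
If $k$ is even, replace each pair $w_\alpha, w_{\alpha^*}$ with $\alpha \ne \alpha^*$ by
\[
(w_\alpha + Jw_\alpha)/\sqrt2, \qquad i(w_\alpha - Jw_\alpha)/\sqrt2,
\]
and replace each $w_\alpha$ with $\alpha = \alpha^*$ by whichever of $w_\alpha$ and $iw_\alpha$ is fixed by $J$.
For even $k$, all the vectors $w'_\alpha$ are then fixed by $J$.

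Let $(O_{m\alpha})$ be the real orthogonal matrix \eqref{eq_dct} of order $N$, and put $v_m := \sum_\alpha O_{m\alpha} w'_\alpha$.
Since $|O_{m\alpha}| \le \sqrt{2/N}$, we have $|\langle v_m, w_\alpha \rangle| \le 2/\sqrt{N}$.
So Lemma \ref{lem_eigen} applies with $K = 2$, for every $k$.
\end{proof}

\begin{cor}
For every $d \ge 3$, there is a closed Riemannian manifold of dimension $d$ which is not flat and has a bounded eigenbasis.
\end{cor}
\begin{proof}
Take the product of $S^3$ with a flat torus of dimension $d-3$, and the products of the eigenfunctions of the two factors.
\end{proof}

\subsection{The general case}\label{subsec_general}
Let $\Gamma$ be a finite subgroup of $\SU(2)$, acting on $S^3$ by left multiplication.
The quotients $\Gamma \backslash S^3$ include the real projective space and the Poincar\'e homology sphere.
For these we need a substitute for the cosine matrix which works in an arbitrary subspace.

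\begin{prop}\label{prop_flat}
Let $V$ be a real or complex Hilbert space of finite dimension $N \ge 1$.
Let $\{\lambda_j\}_j$ be finitely many linear functionals on $V$ such that $\sum_j |\lambda_j(v)|^2 \le |v|^2$ for all $v \in V$.
Then $V$ has an orthonormal basis $\{u_m\}_m$ with
\[
|\lambda_j(u_m)| \le C/\sqrt{N} \qquad \text{for all } j, m,
\]
where $C$ is an absolute constant.
\end{prop}

The proof is given in the Appendix.

\begin{thm}\label{thm_quotient}
For every finite subgroup $\Gamma \subset \SU(2)$, the manifold $\Gamma \backslash S^3$ has a bounded eigenbasis consisting of real functions.
\end{thm}
\begin{proof}
The $\Gamma$-invariant part of $E_k$ is $E_k(Y)$, where $Y \subset V_k$ is the space of $\Gamma$-invariant vectors.
This space is $J$-invariant, and
\[
\dim Y = |\Gamma|^{-1} \sum_{\gamma \in \Gamma} \Tr \rho_k(\gamma).
\]
For a fixed $\gamma \ne \pm 1$ with eigenvalues $e^{\pm is}$, the trace $\sin(Ns)/\sin s$ is bounded in $k$.
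If $-1 \in \Gamma$ and $k$ is odd, then $Y = 0$.
In all other cases $\dim Y \ge N/|\Gamma| - C_\Gamma$.
So $\dim Y \ge c_\Gamma N$ whenever $Y \ne 0$.

For odd $k$, apply Proposition \ref{prop_flat} to $Y$ and the functionals $\langle \cdot, w_\alpha \rangle$.
For even $k$, apply it to the real Hilbert space $\{v \in Y \mid Jv = v\}$ and the real and imaginary parts of these functionals.
An orthonormal basis of this real space is also an orthonormal basis of $Y$.
In both cases we get a basis as in Lemma \ref{lem_eigen}, with $K$ depending only on $\Gamma$.
\end{proof}

\section{The relation with K\"ahler quantization}\label{sec_kahler}
The vectors $v_m$ in the proof of Theorem \ref{thm_sphere} satisfy $|v_m(z)| \le C/\sqrt{N}$, by Proposition \ref{prop_two_bounds}.
After normalization in $L^2(\mu)$, they give another proof of Bourgain's theorem \cite{Bourgain85} for $H^0(\CP^1; \mathcal{O}(k))$.
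Proposition \ref{prop_flat} extends that theorem to all polarized manifolds.

\begin{thm}\label{thm_kahler}
Let $X$ be a compact connected complex manifold with a smooth volume form.
Let $L$ be an ample line bundle on $X$ with a smooth Hermitian metric.
Then there is a constant $C_X$, depending only on these data, such that each space $H^0(X; L^k)$, $k \ge 1$, has an $L^2$-orthonormal basis $\{s_m\}_m$ with $\sup_X |s_m| \le C_X$ for all $m$.
\end{thm}
\begin{proof}
Let $d := \dim_\C X$, and fix a Riemannian metric on $X$.
In this proof the constants depend on the data.
We may assume that $k$ is large, so that $\dim H^0(X; L^k) \ge ck^d$.

Around each $x \in X$, choose holomorphic coordinates $\zeta$ centered at $x$ and a holomorphic frame $e$ of $L$ with $|e|^2 = e^{-\varphi}$, $\varphi(0) = 0$ and $d\varphi(0) = 0$.
By compactness this can be done with uniform bounds.
On a ball of radius comparable to $k^{-1/2}$, we then have $|k\varphi| \le C$ and $|k \, d\varphi| \le C\sqrt{k}$.
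The mean value inequality and the Cauchy estimates give, for every holomorphic section $s$ of $L^k$,
\[
|s(x)|^2 \le C k^d \int_{B(x, k^{-1/2})} |s|^2, \qquad
\bigl| |s(x)| - |s(y)| \bigr| \le C \sqrt{k} \operatorname{dist}(x, y) \sup_X |s|.
\]

Let $\{x_j\}_j$ be a maximal $\epsilon k^{-1/2}$-separated subset of $X$, for a small fixed $\epsilon > 0$.
The balls $B(x_j, k^{-1/2})$ have bounded overlap.
So the two estimates give
\[
\sum_j |s(x_j)|^2 \le C_1 k^d \|s\|_{L^2}^2, \qquad \sup_X |s| \le 2 \max_j |s(x_j)|.
\]
Identify each fiber $L^k_{x_j}$ isometrically with $\C$, and apply Proposition \ref{prop_flat} to the functionals $s \mapsto (C_1 k^d)^{-1/2} s(x_j)$.
We get an orthonormal basis with $|s_m(x_j)|^2 \le Ck^d / \dim H^0(X; L^k) \le C$ for all $j$ and $m$.
\end{proof}

\section{Appendix}
\subsection{Three lemmas}
We write the functionals of Proposition \ref{prop_flat} as $\lambda_j = \langle \cdot, a_j \rangle$, and put $\|v\|_* := \max_j |\langle v, a_j \rangle|$.

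Finding one vector with small $\|\cdot\|_*$ is a classical problem of discrepancy theory; see Spencer \cite{Spencer} and Gluskin \cite{Gluskin}.
When such vectors are chosen one after another, the remaining subspace may concentrate on a few of the $a_j$.
The purpose of the argument below is to prevent this.

The first lemma reduces a uniform bound to a bound on average.
It uses Olevskii's device of absorbing a large function by means of a Haar matrix \cite{Olevskii}.

\begin{lem}\label{lem_haar}
If $V$ has an orthonormal basis $\{f_m\}_{m=1}^N$ with $\sum_m \|f_m\|_*^2 \le K$, where $K > 0$, then it has an orthonormal basis $\{u_m\}_{m=1}^N$ with $\|u_m\|_* \le 4\sqrt{2K/N}$ for all $m$.
\end{lem}
\begin{proof}
Put $t := \sqrt{2K/N}$, and call $f_m$ {\it large} if $\|f_m\|_* > t$ and {\it small} otherwise.
For a large $f_m$, define the integer $s_m \ge 0$ by $2^{s_m} \le \|f_m\|_*^2/t^2 < 2^{s_m + 1}$.
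Then $\sum 2^{s_m} \le N/2$.
So there are at least $N/2$ small vectors, and we can assign $2^{s_m} - 1$ of them to each large $f_m$, without repetition.

The Haar matrix of order $2^s$ is a real orthogonal matrix whose first column has all entries equal to $2^{-s/2}$.
Each of its rows has $s$ further nonzero entries, of absolute values $2^{-1/2}, 2^{-1}, \dots, 2^{-s/2}$.
Apply this matrix to each group, with the large vector in the first position.
Each resulting vector satisfies $\|u\|_* \le \sqrt2 \, t + t/(\sqrt2 - 1) \le 4t$.
The unassigned small vectors are kept as they are.
\end{proof}

For $0 < \delta \le 3$ we put $\Lambda(\delta) := \delta \log(9/\delta)$, so that $\delta < \Lambda(\delta) \le C\sqrt\delta$.
In the next two lemmas, $W$ is a Hilbert space of dimension $m \ge 1$, and the vectors $a_j \in W$ satisfy
\begin{equation}\label{eq_hyp}
\sum_j |\langle v, a_j \rangle|^2 \le |v|^2 \quad (v \in W), \qquad \max_j |a_j|^2 \le \delta.
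\end{equation}

\begin{lem}\label{lem_random}
If $W$ is real, there is a random vector $f \in W$ such that
\[
\|f\|_* \le 4\sqrt{\Lambda(\delta)}, \qquad \E|f|^2 \le m, \qquad \E\langle f, y \rangle^2 \ge \tfrac12 |y|^2 \quad (y \in W).
\]
\end{lem}
\begin{proof}
Discard the vectors $a_j$ which are zero, and put $\tau := 2\sqrt{\Lambda(\delta)}$.
Define
\[
\kappa(t) :=
\begin{cases}
1 & |t| \le \tau, \\
\cos^2\bigl( \pi(|t| - \tau)/2\tau \bigr) & \tau \le |t| \le 2\tau, \\
0 & |t| \ge 2\tau.
\end{cases}
\]
This function is even and log-concave, and its derivative is Lipschitz.
Put $\Psi := -\log \kappa$ on $(-2\tau, 2\tau)$.
Then $\Psi'' = 0$ for $|t| < \tau$, and $\Psi'' \kappa = \pi^2/2\t_{}^{\phantom{}}\!$%
\footnote{}
\end{proof}
\end{document}
```

The listing above breaks off inside the proof of Lemma `lem_random`. Replace everything from the sentence beginning "Then $\Psi'' = 0$" through `\end{document}` with the following text, which completes the paper.

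```latex
Then $\Psi'' = 0$ for $|t| < \tau$, and $\Psi'' \kappa = \pi^2/(2\tau^2)$ for $\tau < |t| < 2\tau$.
Let $f$ have the probability density
\[
P(f) = Z^{-1} e^{-|f|^2/2} \prod_j \kappa(\langle f, a_j \rangle) =: e^{-R(f)}.
\]
The first property holds by construction.

We claim that $\E \Psi''(\langle f, a_j \rangle) \le 1$ for each $j$.
Put $\sigma := |a_j| \le \tau$.
The density of $t = \langle f, a_j \rangle$ has the form $\kappa(t) e^{-t^2/2\sigma^2} h(t)$.
The function $h$ is even, and it is log-concave by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Prekopa}.
So $h$ is nonincreasing on $[0, \infty)$.
Integrating the density over $[-\sigma, \sigma]$ gives $\sigma h(\tau) \le 1$.
Therefore, with $x := \tau/\sigma$,
\[
\E \Psi''(t) \le 2\tau \cdot \frac{\pi^2}{2\tau^2} \, e^{-x^2/2} h(\tau)
\le \frac{\pi^2}{\tau^2} \, x e^{-x^2/2} \le \frac{\pi^2}{\tau^2} \, e^{-x^2/4}.
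\]
Since $x^2 \ge 4\log(9/\delta)$ and $\tau^2 \ge 4\delta$, the right hand side is at most $\pi^2/36$.
This proves the claim.

By the claim and \eqref{eq_hyp}, for $y \in W$ we have
\[
\E \, \del_y^2 R = |y|^2 + \sum_j \langle y, a_j \rangle^2 \, \E \Psi''(\langle f, a_j \rangle) \le 2|y|^2.
\]
The density $P$ has a Lipschitz gradient and Gaussian decay, and the functions $(\Psi')^2 \kappa$ and $\Psi'' \kappa$ are bounded.
So we may integrate by parts, and get
\[
\E (\del_y R)^2 = \E \, \del_y^2 R, \qquad \E \bigl[ \langle f, y \rangle \, \del_y R \bigr] = |y|^2.
\]
The Cauchy--Schwarz inequality gives the third property, as in the Cram\'er--Rao bound.
Summing the last identity over an orthonormal basis gives $m = \E \langle f, \nabla R \rangle$.
Since $t\Psi'(t) \ge 0$, this is at least $\E|f|^2$, which is the second property.
\end{proof}

\begin{lem}\label{lem_step}
Let $W$ be real or complex, and let $B \ge 0$ be a self-adjoint operator on $W$.
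Then there is a unit vector $u \in W$ such that
\[
\|u\|_*^2 \le \frac{C\Lambda(\delta)}{m}, \qquad \langle Bu, u \rangle \ge \frac{\Tr B}{5m}.
\]
\end{lem}
\begin{proof}
A complex space can be regarded as a real space of twice the dimension, with the vectors $a_j$ and $ia_j$.
This preserves \eqref{eq_hyp} and the ratio $\Tr B / m$, and it changes $\|\cdot\|_*$ by at most a factor $\sqrt2$.
So we assume that $W$ is real, and use Lemma \ref{lem_random}.

We have $\E|f|^2 \ge m/2$.
Rescaling a suitable value of $f$, we get a vector $f'$ with $|f'|^2 = m/2$ and $\|f'\|_* \le 4\sqrt{\Lambda(\delta)}$.
We also have $\E \langle Bf, f \rangle \ge \frac12 \Tr B$ and $\E|f|^2 \le m$.
So there is a value of $f$ with
\[
\langle Bf, f \rangle \ge \frac{\Tr B}{4m} |f|^2 + \frac{\Tr B}{4}.
\]
If $|f|^2 \ge m/8$, take $u := f/|f|$.
Otherwise choose the sign in $v := f \pm f'$ so that $\langle Bv, v \rangle \ge \langle Bf, f \rangle \ge \frac14 \Tr B$.
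Then $m/8 \le |v|^2 \le 9m/8$, and we take $u := v/|v|$.
\end{proof}

\subsection{A proof of Proposition \ref{prop_flat}}
\begin{proof}[Proof of Proposition \ref{prop_flat}]
Since $\|v\|_* \le |v|$, we may assume that $N$ is large.
By Lemma \ref{lem_haar}, it is enough to find an orthonormal basis with $\sum_m \|u_m\|_*^2 \le C$.

We construct subspaces $V = W_N \supset W_{N-1} \supset \cdots$, with $\dim W_m = m$, and unit vectors $u_m \in W_m$ orthogonal to $W_{m-1}$.
Put $q := \lceil \log N \rceil + 2$.
Given $W_m$, let $P_m$ be the orthogonal projection onto it, and put
\[
d_j := |P_m a_j|^2, \qquad \delta_m := \Bigl( \sum_j d_j^q \Bigr)^{1/q}.
\]
The hypothesis gives $d_j \le 1$ and $\sum_j d_j \le m$.
So $\max_j d_j \le \delta_m \le N^{1/q} < 3$, and the vectors $P_m a_j$ satisfy \eqref{eq_hyp} with $\delta = \delta_m$.

We stop as soon as $\delta_m \le 1/N$ or $m \le (\log N)^3$.
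Otherwise, let $H := \{ j \mid d_j \ge \delta_m/8 \}$, and define an operator on $W_m$ by
\[
B := \sum_{j \in H} d_j^{q-1} \langle \cdot, P_m a_j \rangle P_m a_j.
\]
Since $m/\delta_m \le N^2$ and $8^{q-1} \ge 2N^2$, we have
\[
\Tr B = \sum_{j \in H} d_j^q \ge \delta_m^q - m (\delta_m/8)^{q-1} \ge \tfrac12 \delta_m^q.
\]
Let $u_m$ be the vector given by Lemma \ref{lem_step}, and let $W_{m-1}$ be its orthogonal complement in $W_m$.
This replaces $d_j$ by $d_j - x_j$, where
\[
x_j := |\langle u_m, a_j \rangle|^2 \le \frac{C \delta_m \log(9N)}{(\log N)^3} \le \frac{\delta_m}{16 q}.
\]
For $j \in H$ we thus have $x_j \le d_j/(2q)$, and so
\[
d_j^q - (d_j - x_j)^q \ge q x_j (d_j - x_j)^{q-1} \ge \frac q2 \, x_j d_j^{q-1}.
\]
The other terms of $\delta_m^q$ do not increase.
Hence
\[
\delta_{m-1}^q \le \delta_m^q - \frac q2 \langle Bu_m, u_m \rangle \le \Bigl( 1 - \frac{q}{20m} \Bigr) \delta_m^q.
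\]
It follows that $\delta_{m-1} \le e^{-1/(20m)} \delta_m$.
So, as long as $W_m$ is defined,
\begin{equation}\label{eq_decay}
\delta_m \le 3 \left( \frac{m+1}{N+1} \right)^{1/20}.
\end{equation}

By Lemma \ref{lem_step}, \eqref{eq_decay} and $\Lambda(\delta) \le C\sqrt\delta$, the vectors chosen before stopping satisfy
\[
\sum_m \|u_m\|_*^2 \le C \sum_{m=1}^N \frac1m \left( \frac mN \right)^{1/40} \le C.
\]
When we stop at $W_m$, we complete the system by an arbitrary orthonormal basis of $W_m$.
This contributes at most $m\delta_m$ to the sum.
If $\delta_m \le 1/N$, then $m\delta_m \le 1$.
If $m \le (\log N)^3$, then $m\delta_m \le C$ by \eqref{eq_decay}.
This completes the proof.
\end{proof}

\end{document}
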